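\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\title[Stability of general direct images]{The direct image of a general vector bundle is stable in large genus or large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Beauville conjectured that the direct image of a general vector bundle under a finite morphism of smooth projective curves is stable if the target has genus $g\geq 2$. Over the complex numbers we prove this for line bundles and every morphism, provided that $g\geq 10^6$.

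As a consequence, the conjecture holds for bundles of rank $r$ whenever $r(g-1)\geq 10^6$, and thus for all but finitely many pairs $(r,g)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi:D\to C$ be a finite morphism of degree $n$ between smooth projective complex curves, where $C$ has genus $g\geq 2$. The direct image of a stable bundle need not be stable. For example, $\mathcal{O}_C$ destabilizes $\pi_*\mathcal{O}_D$ if $\pi$ is ramified. Beauville conjectured in \cite{b00}, see also \cite{b06}, that this happens only for special bundles: for every $\pi$, the direct image of a general vector bundle of any rank and degree should be stable.

Beauville proved this for \'etale covers, for covers whose degree is bounded by a linear function of the genus, and for line bundles of small Euler characteristic. For suitable spectral covers it goes back to Beauville, Narasimhan, and Ramanan \cite{bnr}. Coskun, Larson, and Vogt \cite{clv} proved the conjecture for the general cover in each component of a Hurwitz space. Their argument degenerates the cover, and the case of an arbitrary cover is recorded as open in \cite[Remark 6.7]{survey}. The analogous question for the Frobenius morphism was answered by Mehta and Pauly \cite{mp} and by Sun \cite{sun}.

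We treat all covers of all curves whose genus exceeds an absolute constant. There is no condition on the degree, the ramification, or the monodromy.

\begin{thmx}[Theorem \ref{theorem-line}]
Let $\pi:D\to C$ be a finite morphism of smooth projective complex curves, where $C$ has genus $g\geq 10^6$. Let $d\in\mathbb{Z}$. Then $\pi_*L$ is stable for general $L\in\Pic^d_D$.
\end{thmx}

Direct images under \'etale covers allow us to trade genus for rank:

\begin{thmx}[Theorem \ref{theorem-rank}]
Let $\pi:D\to C$ be a finite morphism of smooth projective complex curves, where $C$ has genus $g\geq 2$. Let $d\in\mathbb{Z}$ and $r\geq 1$ with $r(g-1)\geq 10^6$. Then the direct image of a general vector bundle of rank $r$ and degree $d$ on $D$ is stable.
\end{thmx}

The constant is not optimized. We do not settle the finitely many remaining pairs $(r,g)$. Neither do we address the case $g=1$, for which Beauville predicted semistability.

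The proof rests on a dimension estimate: a general $\pi_*L$ has no subsheaves of nearly maximal slope that depend on substantially fewer than $n(g-1)$ parameters. This rules out destabilizing subbundles of rank up to about $\sqrt n$. To reach this range we start with a destabilizing subbundle and its quotient. We compare them for nearby line bundles and take kernels and cokernels repeatedly. This is a Euclidean algorithm on vector bundles, a device familiar from \cite{ks}. The main work is to bound its total loss of slope independently of $n$. If the algorithm stops early, it produces a pencil of nearly invertible morphisms. The spectral curve of this pencil then provides a subsheaf with few parameters.

We proceed as follows. Section \ref{section-few} contains the dimension estimate. In Section \ref{section-growth} we show that a family of subsheaves spans the direct image after about $\sqrt n$ modifications of the line bundle. In Section \ref{section-pairs} we define the objects on which the algorithm operates, and in Section \ref{section-euclid} we run it. The last section proves the two theorems.

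\subsection*{Notation}
We work over $\mathbb{C}$. Varieties are irreducible. Throughout, $\pi:D\to C$, $n$, and $g\geq 2$ are as above, and $g_D$ is the genus of $D$. We fix $d\in\mathbb{Z}$ and write
\[
\mu:=\frac{d-g_D+1}{n}+g-1
\]
for the slope of $\pi_*L$, $L\in\Pic^d_D$. The word ``dually'' refers to the isomorphism $(\pi_*L)^\vee\cong\pi_*(L^{-1}\otimes\omega_\pi)$, where $\omega_\pi$ is the relative canonical bundle.

For a divisor $E$ on $D$ we identify the generic fibres of $\pi_*L$ and $\pi_*L(E)$. They form an $n$-dimensional vector space over $\mathbb{C}(C)$. The rank of a morphism of bundles is its rank on generic fibres. We use freely that semistability is preserved by finite pullback and by tensor products.

Constructions in families, such as kernels or Harder--Narasimhan filtrations, are carried out over a dense open subset of the base. After such a shrinking, dominant morphisms of varieties are smooth.

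\section{Subsheaves of a general direct image}
\label{section-few}

We collect three restrictions on the subsheaves of a general $\pi_*L$. The first is well known.

\begin{lemma}
\label{lemma-slopes}
For general $L\in\Pic^d_D$ all Harder--Narasimhan slopes of $\pi_*L$ lie in $[\mu-1,\mu+1]$.
\end{lemma}

\begin{proof}
After twisting by a line bundle on $C$ we have $g-1\leq\mu<g$. Then $\chi(L)\geq 0$, so $H^1(\pi_*L)=0$. Every quotient bundle thus has non-negative Euler characteristic, that is, slope at least $g-1$. The upper bound is dual.
\end{proof}

Next is the dimension estimate. Its proof uses the first-order study of general twists that goes back to Raynaud \cite{ray}.

\begin{lemma}
\label{lemma-few}
Let $(G_t)_{t\in T}$ be a family of vector bundles of rank $r$ on $C$ with $\mu_{\min}(G_t)\geq\mu-\varepsilon$. Assume that
\[
\dim T+r+n\varepsilon\leq n(g-1).
\]
Then a general $L\in\Pic^d_D$ satisfies $\Hom(G_t,\pi_*L)=0$ for all $t\in T$.
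\end{lemma}

\begin{proof}
Assume the contrary and put $c=\dim T$. Then for some $t$ and $V:=\pi^*G_t^\vee$ the locus of $L\in\Pic^d_D$ with $H^0(V\otimes L)\neq 0$ has codimension at most $c$. Adding a variable point of $D$ raises the dimension of every proper subvariety of a Picard variety of $D$. Hence $H^0(V\otimes L)\neq 0$ for all $L$ of degree at least $d+c$.

For such $L$ let $V_L\subseteq V$ be the subbundle such that $V_L\otimes L$ is generically spanned by $H^0(V\otimes L)$. We have $V_L\subseteq V_{L(x)}$ for $x\in D$. Thus there is a $j$ with $d+c\leq j<d+c+r$ such that $V_L$ has the same rank for general $L$ of degree $j$ and of degree $j+1$. Then $V_L=V_{L(x-x')}$ for any $x,x'\in D$ and general $L\in\Pic^j_D$. So $V':=V_L$ does not depend on the general $L\in\Pic^j_D$.

For general $L$ the sections of $V'\otimes L$ extend to all first-order deformations of $L$. By Serre duality the pairing
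\[
H^0(V'\otimes L)\otimes H^0(V'^\vee\otimes L^{-1}\otimes\omega_D)\to H^0(\omega_D)
\]
vanishes. As the first factor spans $V'\otimes L$ generically, the second is zero. Therefore $\chi(V'\otimes L)>0$, and
\[
g_D-1<j+\mu(V')\leq j-n(\mu-\varepsilon).
\]
This gives $n(g-1)<c+r+n\varepsilon$, a contradiction.
\end{proof}

\begin{corollary}
\label{corollary-small}
Let $g\geq 10^6$. A general $\pi_*L$ has no non-zero subsheaf of rank at most $\frac35\sqrt n$ and slope at least $\mu-10^4$.
\end{corollary}

\begin{proof}
It suffices to exclude stable subsheaves. By Lemma \ref{lemma-slopes} they lie in finitely many families of dimension at most $\frac{9}{25}n(g-1)+1$. Apply Lemma \ref{lemma-few}.
\end{proof}

The third restriction says that the obstruction to deforming a subbundle vanishes. The same principle is used for isomonodromic deformations in \cite{ll}.

\begin{lemma}
\label{lemma-poles}
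Let $Z\to\Pic^d_D$ be a smooth morphism and let
\[
0\to F\to\pi_*L\to Q\to 0
\]
be a member of a family of exact sequences of vector bundles over $Z$. For general $x\in D$ there is a rational map $s_x:F\dashrightarrow Q$ with the following properties:
\begin{enumerate}[(i)]
\item It is regular on a subsheaf of $F$ of colength at most $1$, and away from $\pi(x)$.
\item Let $A\subseteq F$ and $B^\vee\subseteq Q^\vee$ be non-zero subsheaves. For general $x$ the induced map $A\dashrightarrow B$ has a pole at $\pi(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $\pi$ is \'etale over $y=\pi(x)$, so that the fibre $L_x$ is a direct summand of the fibre $(\pi_*L)_y$. A simple principal part at $x$ defines a class in $H^1(\mathcal{O}_D)$, that is, a first-order deformation of $L$. By smoothness $F$ extends to this deformation. So the class dies under
\[
H^1(\pi_*\mathcal{O}_D)\to H^1(\mathcal{E}nd(\pi_*L))\to H^1(\mathcal{H}om(F,Q)).
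\]
Hence there is a morphism $s_x:F\to Q(y)$ whose polar part is the composition $F_y\to L_x\to Q_y$. This gives (i). As $D$ is irreducible, $A_y\to L_x$ and $L_x\to B_y$ are non-zero for general $x$. This gives (ii).
\end{proof}

\section{Growth under modifications}
\label{section-growth}

In this section we show that a family of subsheaves, together with its twists by $\Pic^0_C$, spans the direct image after few modifications of the line bundle.

\begin{proposition}
\label{proposition-growth}
Let $U\to\Pic^e_D$, $u\mapsto L_u$, be a smooth morphism and let $A_u\subseteq\pi_*L_u$ be a family of non-zero subsheaves. For $j\geq 0$ and $L\in\Pic^{e+j}_D$ let $N_j(L)\subseteq\pi_*L$ be the subbundle generically spanned by the $A_u\otimes\xi$, for all $u\in U$, $z_1,\dots,z_j\in D$, and $\xi\in\Pic^0_C$ such that
\[
L\cong L_u(z_1+\dots+z_j)\otimes\pi^*\xi.
\]
If $k\geq 4\sqrt n$, then $N_k(L)=\pi_*L$ for general $L$.
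\end{proposition}

\begin{proof}
Put $P_j=\Pic^{e+j}_D$ and $N_{-1}=0$. We take sums of subbundles in the generic fibre. The space of tuples $(u,z_1,\dots,z_j,\xi)$ is smooth over $P_j\times D^j$. Hence the $N_j(L)$ form an algebraic family over a dense open subset of $P_j$. For $i\leq j$, the bundle $N_j(L)$ contains all $N_{j-i}(L(-z_1-\dots-z_i))$ and is spanned by those with $z_1,\dots,z_i$ general. By construction
\begin{equation}
\label{equation-twist}
N_j(L\otimes\pi^*\xi)=N_j(L)\otimes\xi\quad\text{for }\xi\in\Pic^0_C.
\end{equation}
Let $\nu_j=\rk N_j-\rk N_{j-1}$, computed at general line bundles. Then $\nu_0\geq 1$ and $\sum\nu_j\leq n$.

\emph{Step 1: If $\nu_j=0$, then $\rk N_{j-1}=n$.}
For any $x,z\in D$ and general $L$, the bundles $N_{j-1}(L)$, $N_j(L(z))$, and $N_{j-1}(L(z-x))$ have the same generic fibre. Apply this repeatedly along the divisor of a function $h$ generating $\mathbb{C}(D)$ over $\mathbb{C}(C)$. We find that this generic fibre is stable under multiplication by $h$. Being non-zero, it has dimension $n$.

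\emph{Step 2: A dichotomy.}
This step is modelled on Green's restriction theorem \cite{green}. For $j\geq 1$ consider the condition
\begin{equation}
\label{equation-two}
N_j(L)=N_{j-1}(L(-x))+N_{j-1}(L(-z))\quad\text{for general }(L,x,z).
\end{equation}
If it holds for $j$, then it holds for $j+1$: apply it to $L(-z')$ and sum over general $z'$. We claim that $\nu_j\geq j+1$ if it fails for $j$.

For general $L,x,z_1,\dots,z_{j+1}$ and $0\leq i\leq j+1$ put
\[
E_i(z_1,\dots,z_i)=N_{j-i}(L(-z_1-\dots-z_i))+N_{j-1}(L(-x)).
\]
This is a descending chain from $N_j(L)$ to $N_{j-1}(L(-x))$. Suppose that $E_i=E_{i+1}$ for some $i\leq j$. If $i=0$, this is \eqref{equation-two}. Otherwise symmetry gives $E_i(z_1,\dots,z_i)=E_i(z_2,\dots,z_{i+1})$. So $E_i$ is independent of the general points. It then equals its span over all such points, which is $E_0$, and \eqref{equation-two} holds again. Thus the chain is strict if \eqref{equation-two} fails, and the claim follows.

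\emph{Step 3: If \eqref{equation-two} holds for $j$ and $\nu_{j+1}>0$, then $\nu_{j-1}\geq\nu_j\geq\nu_{j+1}$, and one of the inequalities is strict.}
Fix a general $x\in D$. Let $K_i(L)$ be $N_i(L)/N_{i-1}(L(-x))$ modulo torsion. It has rank $\nu_i$. For $i=j,j+1$ and general $(z,L)$ the morphism
\begin{equation}
\label{equation-K}
K_{i-1}(L)\to K_i(L(z))
\end{equation}
is generically surjective by \eqref{equation-two}. This gives the inequalities. Assume that both are equalities.

Let $\mathcal{L}_i$ be the Poincar\'e bundle on $D\times P_i$ that is trivial on $\{x\}\times P_i$. Use it to assemble the $K_i(L)$ into a torsion-free sheaf $\mathcal{K}_i$ on $C\times P_i$, a quotient of the saturated subsheaf of $(\pi\times\mathrm{id})_*\mathcal{L}_i$ defined by $N_i$. Let $\alpha:D\times P_{i-1}\to P_i$ send $(z,L)$ to $L(z)$. In coordinates $(x',z,L)$ on $D\times D\times P_{i-1}$ we have
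\[
\alpha^*\mathcal{L}_i\cong\mathcal{L}_{i-1}(\{x'=z\}-\{z=x\}).
\]
So \eqref{equation-K} defines a morphism $\mathcal{K}_{i-1}\to\alpha^*\mathcal{K}_i(\{z=x\})$ on $C\times D\times P_{i-1}$. By the definition of $K_i$ it vanishes along $\{z=x\}$. Taking determinants, we obtain for $i=j,j+1$ an effective divisor $H_i$ on $C\times D\times P_{i-1}$ with
\[
\mathcal{O}(H_i)\cong\alpha^*\det\mathcal{K}_i\otimes(\det\mathcal{K}_{i-1})^{-1}.
\]

Let $c$ be the degree of $\det\mathcal{K}_j$ on a curve $z\mapsto(y,L(z))$ in $C\times P_j$. It has the same degree on a curve $z\mapsto(y,L(-z))$, as $-1$ acts trivially on the second cohomology of an abelian variety. Hence $H_j$ has degree $c$ on the curves $z\mapsto(y,z,L)$, and $H_{j+1}$ has degree $-c$ on the curves $z\mapsto(y,z,L(-z))$. Both families of curves cover the ambient variety, so $c=0$.

For general $L$ the restriction of $H_j$ to $C\times D\times\{L\}$ is therefore pulled back from $C$. Thus $\det K_j(L(z))$ is independent of $z$. As $D$ generates its Jacobian, the morphism $P_j\to\Pic_C$ defined by $\det\mathcal{K}_j$ is constant. But by \eqref{equation-twist}, twisting $L$ by $\pi^*\xi$ twists $\det K_j(L)$ by $\xi^{\otimes\nu_j}$. This is a contradiction.

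\emph{Step 4: Conclusion.}
Let $j_0$ be the first index satisfying \eqref{equation-two}. Step 2 gives $j_0^2/2\leq n$. Assume that $\rk N_k<n$ and $k\geq j_0$. By Steps 1 and 3, the sequence $\nu_{j_0},\dots,\nu_{k+1}$ is positive and takes no value three times. Hence $(k+2-j_0)^2/4\leq n$, and $k<(2+\sqrt2)\sqrt n$.
\end{proof}

\section{Marked pairs}
\label{section-pairs}

In this section and the next we assume that $\pi_*L$ is not stable for general $L\in\Pic^d_D$. By the existence of relative Quot schemes, there are a variety $Z$, a smooth morphism $Z\to\Pic^d_D$, and a family over $Z$ of exact sequences of non-zero vector bundles
\[
0\to F\to\pi_*L\to Q\to 0,\qquad\mu(F)\geq\mu(Q).
\]
We want to map subsheaves of $F$ to quotients of $Q$ that belong to other line bundles. For this we record points at which they have been modified.

\begin{definition}
A \emph{marked pair of level $k$} consists of a partition $\{1,\dots,k\}=I\sqcup J$, varieties $U$ and $V$, smooth morphisms $U\to Z\times D^I$ and $V\to Z\times D^J$, and families of non-zero subsheaves
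\[
A_u\subseteq F_u\cap\pi_*L_u\Big(-\sum_{i\in I}x_i\Big),\qquad
B_v^\vee\subseteq Q_v^\vee\cap\Big(\pi_*L_v\Big(\sum_{i\in J}x_i\Big)\Big)^\vee .
\]
Here the \emph{marks} $x_i$ are the coordinates of $u\in U$ in $D^I$ and of $v\in V$ in $D^J$. We write $a=\rk A_u$ and $b=\rk B_v$, so that $a+b\leq n$.

A second marked pair \emph{refines} the first if $I'\supseteq I$, $J'\supseteq J$, and there are dominant morphisms $U'\to U\times D^{I'\setminus I}$ and $V'\to V\times D^{J'\setminus J}$, compatible with $Z$ and the marks, under which $A'\subseteq A$ and $B'^\vee\subseteq B^\vee$.

For $S\subseteq\{1,\dots,k\}$ let $W_S\subseteq U\times V\times D^S\times\Pic^0_C$ be the scheme of tuples $(u,v,(z_i)_{i\in S},\xi)$ with
\[
L_v\cong L_u\Big(\sum_{i\in S}(z_i-x_i)\Big)\otimes\pi^*\xi.
\]
Each of its points defines, up to a scalar, a morphism
\[
A_u\otimes\xi\to\pi_*L_u\Big(-\sum_{i\in I}x_i\Big)\otimes\xi\to\pi_*L_v\Big(\sum_{i\in J}x_i\Big)\to B_v,
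\]
which we call a \emph{link of type $S$}. The marked pair is \emph{orthogonal} if all links of all types vanish.
\end{definition}

These notions are self-dual. The scheme $W_S$ is smooth over $U\times D^{S\cap J}\times D^S$ and over $V\times D^{S\cap I}\times D^S$, and the rank of a link is lower semicontinuous on $W_S$.

\begin{lemma}
\label{lemma-level}
An orthogonal marked pair has level $k<4\sqrt n$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{proposition-growth} to $A_u\subseteq\pi_*L_u(-\sum_Ix_i)$. The links of type $\{1,\dots,k\}$ vanish, so $N_k(L_v(\sum_Jx_i))$ maps to zero in $B_v$.
\end{proof}

The next two lemmas bound the rank of a link. In both we permute points to produce a block diagonal matrix.

\begin{lemma}
\label{lemma-cube}
Assume that a link of type $S$ has rank $\rho$ and that all links of types $S'\subsetneq S$ vanish. Then $2^{|S|}\rho\leq n$.
\end{lemma}

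\begin{proof}
The open subset of $W_S$ where the rank is at least $\rho$ dominates $\Pic_D^{d-|S|}\times D^S\times D^S$ via
\[
\Big(L_0:=L_u\Big(-\sum_{i\in S}x_i\Big),\ (x_i)_{i\in S},\ (z_i)_{i\in S}\Big).
\]
The group $(\mathbb{Z}/2)^S$ acts on the target by exchanging $x_i$ and $z_i$. Lift every point of a general orbit to this open subset. For $\epsilon\in(\mathbb{Z}/2)^S$ we obtain from $A_u$ and $B_v\otimes\xi^{-1}$ a subspace $A^\epsilon$ and a quotient $B^\epsilon$ of the generic fibre of $\pi_*L_0$.

The map $A^\epsilon\to B^{\epsilon'}$ is a link of type $\{i\in S\mid\epsilon_i=\epsilon'_i\}$. So it has rank at least $\rho$ if $\epsilon=\epsilon'$ and is zero otherwise. The map $\bigoplus A^\epsilon\to\bigoplus B^\epsilon$ factors through a space of dimension $n$, and the claim follows.
\end{proof}

\begin{lemma}
\label{lemma-drop}
Let $\mathbf{P}_0,\mathbf{P}_1,\mathbf{P}_2$ be marked pairs of levels $l$, $k$, and $k+1$, each refining the previous one. Assume that $\mathbf{P}_1$ is orthogonal and that $\mathbf{P}_2$ has a link of type $S$ and rank $\rho>0$. Then
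\[
(k-l-|S|)\rho\leq(a_0+b_0)-(a_1+b_1),
\]
where subscripts indicate the marked pair.
\end{lemma}

\begin{proof}
We have $k+1\in S$, since otherwise the link would factor through a link of $\mathbf{P}_1$. Let $R=I_1\setminus(I_0\cup S)$. We show $|R|\rho\leq a_0-a_1$. Adding the dual inequality then proves the lemma.

The open subset of $W_S$ where the rank is at least $\rho$ dominates $U_0\times D^{I_1\setminus I_0}\times D$, the last coordinate being $x_{k+1}$. Choose a general point $\zeta_0$ of this product. For $p\in R$ let $\zeta_p$ arise from $\zeta_0$ by exchanging $x_p$ and $x_{k+1}$. Lift $\zeta_p$ to the open subset for each $p\in R\cup\{0\}$. Let $A^p$ and $B^p$ be the members of $\mathbf{P}_1$ under the lift, the latter twisted by $\xi^{-1}$.

All $A^p$ lie in the same member $A$ of $\mathbf{P}_0$, and $A^p\to B^p$ has rank at least $\rho$ on generic fibres. Let $p\in R$ and $q\neq p$. The mark of index $p$ of $A^q$ is the last coordinate of $\zeta_p$, and the marks with index in $S\cap I_1$ agree for $A^p$ and $A^q$. Hence $A^q\to B^p$ is a link of $\mathbf{P}_1$ of type $(S\setminus\{k+1\})\cup\{p\}$, and it vanishes. On generic fibres, the map $A\to\bigoplus_{p\in R}B^p$ therefore has rank at least $|R|\rho$ and kills $A^0$. Thus $a_0\geq a_1+|R|\rho$.
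\end{proof}

\section{A Euclidean algorithm}
\label{section-euclid}

We now refine the pair $(F,Q)$ while controlling the slopes. Assume that $g\geq 10^6$ and put $w=\sqrt n/20$.

\begin{definition}
For vector bundles $A,B$ on $C$ of ranks $a,b\geq 1$ we write
\[
m=\min(a,b),\quad M=\max(a,b),\quad\gamma=\max(0,\mu(B)-\mu(A)),\quad\Delta=\gamma ab.
\]
A rational map $A\dashrightarrow B$ has \emph{defect at most $c$} if it is regular on a subsheaf of colength at most $c$. A rational map of rank $\rho$ is \emph{almost invertible} if $(M-\rho)m<w^2$.
\end{definition}

\begin{lemma}
\label{lemma-cut}
Let $A,B$ be semistable and let $s:A\dashrightarrow B$ have rank $\rho>0$ and defect at most $c$. Let $K\subseteq A$ and $H\subseteq B$ be the subbundles defined by its kernel and image. Then we have the following:
\begin{enumerate}[(i)]
\item If $\rho<a$, then $\Delta(K,B)\leq\Delta+cb$. If $\rho<b$, then $\Delta(A,B/H)\leq\Delta+ca$.
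\item If $c=0$ and $\rho<m$, then
\[
\min\big(\gamma(K,B),\gamma(A,B/H)\big)\leq\gamma\,\frac{a+b-\rho}{a+b-2\rho}.
\]
\item Let $c=0$ and let $E\subseteq B$ be a subbundle with $\deg E\geq\rk(E)\mu(A)-c'$. Then $A_1=s^{-1}(E)$ satisfies
\[
|\rk A_1-\rk E|\leq M-\rho,\qquad\deg A_1\geq\rk(A_1)\mu(A)-M\gamma-c'.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\alpha=\deg(A/K)-\rho\mu(A)$ and $\beta=\rho\mu(B)-\deg H$. Both are non-negative by semistability, and $\alpha+\beta\leq\rho\gamma+c$. We have
\[
\mu(K)=\mu(A)-\frac{\alpha}{a-\rho},\qquad\mu(B/H)=\mu(B)+\frac{\beta}{b-\rho}.
\]
This gives (i). The smaller of the two fractions is at most $(\alpha+\beta)/(a+b-2\rho)$, which gives (ii). For (iii), note that $A_1$ is the kernel of $A\oplus E\to B$. The image has rank between $\rho$ and $b$ and slope at most $\mu(A)+\gamma$.
\end{proof}

\subsection{The moves}

Start with the marked pair $(F,Q)$ of level $0$ and repeat the following. First replace $A$ and $B^\vee$ by their maximal destabilizing subsheaves. This increases none of $a,b,\gamma$. If now $m<12w$, stop. Otherwise there are three cases.

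\begin{enumerate}[(1)]
\item The pair is orthogonal, say of level $k$. We add a mark on the side of larger rank. If $a\geq b$, this means replacing $U$ by $U\times D$ and $A$ by $A\cap\pi_*L(-\sum_Ix_i-x_{k+1})$. If $a<b$, we proceed dually.
\end{enumerate}
If the pair is not orthogonal, choose a minimal $S$ admitting a non-zero link, and a component of $W_S$ whose general link has rank $\rho>0$. We call these general links the \emph{chosen links}.
\begin{enumerate}[(1),resume]
\item The chosen links are not almost invertible. We pass to their kernels or to their cokernels modulo torsion, parametrized by the chosen component. If $m-\rho\geq w$, we take the side provided by Lemma \ref{lemma-cut} (ii). Otherwise we reduce the side of larger rank.

\item The chosen links are almost invertible. Choose a component $T_0$ of $U\times_ZV$. It dominates $U$ and $V$. Over a variety $T$ dominating $T_0\times D^2$, Lemma \ref{lemma-poles} provides families of maps $s_x,s_{x'}:A\dashrightarrow B$. After a further dominant base change, let $\sigma$ be a non-trivial $\mathbb{C}$-linear combination of them of minimal rank $r$. It has defect at most $2$. We take the first of the following options that applies.
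\begin{enumerate}[(a)]
\item If $\sigma$ is almost invertible, stop.
\item If $r<2w$, stop.
\item If $r>m/4$, reduce the side of larger rank by passing to the kernel or the cokernel of $\sigma$.
\item If $2w\leq r\leq m/4$, let $E\subseteq B$ be the subbundle defined by the image of $\sigma$. Let $A_1\otimes\xi$ be its preimage under a chosen link with target $B$. Define $B_1$ dually, and pass to $(A_1,B_1)$.
\end{enumerate}
\end{enumerate}
In (3d) the $A_1$ are parametrized by a component of $W_S\times_VT$, which dominates $U$ through $W_S$. Thus every move is a refinement.

In (3d) the new ranks lie in $[r-w,r+w]\subseteq[w,m/3]$. By Lemma \ref{lemma-cut} (iii) with $c'=2$ and its dual,
\[
\Delta(A_1,B_1)\leq\gamma a_1b_1+(M\gamma+2)(a_1+b_1)\leq\Delta+2m.
\]
Together with Lemma \ref{lemma-cut} (i) this shows:
\begin{equation}
\label{equation-three}
\text{(3c) and (3d) raise $\Delta$ by at most $2m$ and lower $a+b$ by at least $m/4$.}
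\end{equation}
Note also that $ab\geq w^2$ directly after each move.

\subsection{Slope estimates}

The next lemma is the point where the constant becomes independent of $n$.

\begin{lemma}
\label{lemma-potential}
The algorithm terminates. We have $\gamma\leq 8400$ throughout, and $\Delta\leq 21n$ whenever case {\upshape(3)} is reached.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma-level}, move (1) occurs at most $5\sqrt n$ times. All other moves lower $a+b$. So the algorithm terminates.

Let $\rho_k$ be the largest rank of a chosen link at any level $\geq k$, and $0$ if there is none. This sequence is non-increasing. We claim that
\begin{equation}
\label{equation-sum}
\sum_{k\geq 1}\rho_k\leq 6n.
\end{equation}
For $j\geq -1$ let $k_j$ be the number of $k\geq 1$ with $\rho_k>2^{-j-1}n$. Then $k_{-1}=0$. If $k_j>k_{j-1}$, some chosen link at level $k_j$ has rank greater than $2^{-j-1}n$. Its type has at most $j$ elements by Lemma \ref{lemma-cube}. Apply Lemma \ref{lemma-drop} to this link, with $\mathbf{P}_0$ and $\mathbf{P}_1$ the last pairs of levels $k_{j-1}$ and $k_j-1$. It shows that
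\[
(k_j-k_{j-1}-j-1)\,2^{-j-1}n
\]
is at most the drop of $a+b$ between these two pairs. For different $j$ the drops occur during disjoint parts of the algorithm, so they add up to at most $n$. Hence
\[
\sum_{k\geq 1}\rho_k\leq\sum_{j\geq 0}(k_j-k_{j-1})2^{-j}n\leq 2n+n\sum_{j\geq 0}(j+1)2^{-j}=6n.
\]

For $P>0$ define
\[
\psi_P(a,b)=
\begin{cases}
ab&\text{if }m\leq P,\\
P(a+b-P)&\text{if }m>P.
\end{cases}
\]
This function is non-decreasing in $a$, $b$, and $P$. It satisfies $\min(ab,P^2)\leq\psi_P\leq 2PM$, and $\psi_P\leq P(a+b-P)$ whenever $M\geq P$. At level $k$ we put $P=\rho_k+w$, and we follow the quantity $\Psi=\gamma\,\psi_P(a,b)$. Initially $\Psi=0$, and passing to maximal destabilizing subsheaves does not increase it.

Move (1), leading to level $k$, raises $\gamma$ by at most $1/M$ and does not raise $P$. So it raises $\Psi$ by at most $2(\rho_k+w)$.

Move (2) does not raise $\Psi$. If $m\leq P$, then $\Psi=\Delta$, and this follows from Lemma \ref{lemma-cut} (i). If $m>P$, then $m-\rho>w$, so the move is the one of Lemma \ref{lemma-cut} (ii). The claim then follows from
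\[
(a+b-\rho)(a+b-\rho-P)\leq(a+b-2\rho)(a+b-P),
\]
which is equivalent to $\rho\leq P$.

In case (3) we have $m\leq\rho+w\leq P$, and so $\Psi=\Delta$. By \eqref{equation-three}, these moves raise $\Psi$ by at most $8n$ in total.

Using \eqref{equation-sum} we obtain at all times
\[
\Psi\leq 12n+10w\sqrt n+8n\leq 21n.
\]
This is the bound on $\Delta$ in case (3). Directly after each move we have $\psi_P\geq w^2$, and hence $\gamma\leq 21n/w^2=8400$.
\end{proof}

\begin{proposition}
\label{proposition-pencil}
Let $g\geq 10^6$ and assume that $\pi_*L$ is not stable for general $L\in\Pic^d_D$. Then over a smooth variety $T$ dominating $\Pic^d_D$ there are families of semistable bundles $A\subseteq\pi_*L$ and $B$, of subsheaves $A'\subseteq A$ of colength at most $2$, and of morphisms $s,s':A'\to B$, such that:
\begin{enumerate}[(i)]
\item $a+b\leq n$, $m\geq 12w$, $\Delta\leq 21n$, and $\mu(A)\geq\mu-60$.
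\item Every non-trivial $\mathbb{C}$-linear combination of $s$ and $s'$ is almost invertible.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lemma-slopes}, every marked pair satisfies $\mu(A)\geq\mu-1-\gamma$ and $\mu(B)\leq\mu+1+\gamma$. As $12w=\frac35\sqrt n$, Lemma \ref{lemma-potential} together with Corollary \ref{corollary-small} and its dual shows that $m<12w$ never occurs. So the algorithm stops in case (3). There $\Delta\leq 21n$ and $m\geq 12w$, whence $\gamma\leq 59$ and $M\gamma\leq 700w$.

Suppose that it stops in (3b). Fix a general point of $T_0$ and vary $(x,x')$. By Lemma \ref{lemma-poles} (ii), no proper subbundle of $B$ contains the images of all resulting maps $\sigma$. Each image has rank less than $2w$. Adding at most $4w$ of them, we find a subbundle $E\subseteq B$ with
\[
2w\leq\rk E\leq 4w,\qquad\deg E\geq\rk(E)\mu(A)-8w.
\]
Take the preimage of $E$ under a chosen link. By Lemma \ref{lemma-cut} (iii) it has rank in $[w,5w]$ and slope at least $\mu(A)-708$. As in (3d), it is a subsheaf of a general direct image. This contradicts Corollary \ref{corollary-small}.

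Hence the algorithm stops in (3a). Take $s=s_x$ and $s'=s_{x'}$, and let $A'$ be the subsheaf on which both are regular.
\end{proof}

\section{Stability of the direct image}

It remains to show that the pencils of Proposition \ref{proposition-pencil} do not exist. We use the following theorem of Mukai and Sakai \cite{ms}: a vector bundle $V$ of rank $\kappa$ on a smooth projective curve of genus $g'$ has, for each $1\leq\kappa'\leq\kappa$, a subbundle of rank $\kappa'$ and slope at least $\mu(V)-(1-\kappa'/\kappa)g'$.

\subsection{Line bundles}

\begin{theorem}
\label{theorem-line}
Let $g\geq 10^6$ and $d\in\mathbb{Z}$. Then $\pi_*L$ is stable for general $L\in\Pic^d_D$.
\end{theorem}

\begin{proof}
Assume the contrary and consider a very general member of the family of Proposition \ref{proposition-pencil}. Put $q=w^2/m$ and $\delta=24n/M$. Every member of the pencil has rank greater than $M-q$. As $q\leq m/144$, we have $M\leq\frac{145}{144}m$, and therefore
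\[
qM\leq n/200,\qquad M\gamma+2\leq\delta.
\]

\emph{The spectral curves.}
Change the basis of the pencil so that $s$ has the maximal rank $\rho$. We use Kronecker's normal form \cite[Chapter XII]{gant} over the algebraic closure of $\mathbb{C}(C)$. The pair $(s,s')$ is the direct sum of a square pair $(1,R)$, of $a-\rho$ blocks $\big((1_i\ 0),(0\ 1_i)\big)$ of sizes $i\times(i+1)$, and of $b-\rho$ transposes of such blocks.

For an eigenvalue $\lambda$ of $R$ let $k$ and $l$ be its geometric and algebraic multiplicities. Then $s'-\lambda s$ has rank $\rho-k$. In particular $k\leq q$ if $\lambda\in\mathbb{C}$. Each Galois orbit of eigenvalues $\lambda\notin\mathbb{C}$ defines an integral curve $\Sigma\subset C\times\mathbb{P}^1$, of degree $e\geq 1$ over $C$ and $f\geq 1$ over $\mathbb{P}^1$. Summing over these curves, we have
\begin{equation}
\label{equation-spectral}
\sum_\Sigma el\leq m,\qquad\sum_\Sigma fl\leq\delta.
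\end{equation}
The first inequality is clear. For the second, $\bigwedge^\rho(s'-\lambda s)$ vanishes to order $l$ along $\Sigma$. For a general constant $\lambda$ its divisor of zeros on $C$ has degree at most $\rho\gamma+2\leq\delta$, by the semistability of $A$ and $B$.

\emph{Case 1: $\sum_\Sigma ekl\leq n/2$.}
We show that $A'$ depends on few parameters. Consider
\begin{align*}
\Phi:\mathcal{E}nd(A')\oplus\mathcal{E}nd(B)&\to\mathcal{H}om(A',B)^{\oplus 2},\\
(\alpha,\beta)&\mapsto(s\alpha-\beta s,\ s'\alpha-\beta s'),
\end{align*}
and let $h=\rk\ker\Phi$.

In the normal form, $s$ is the identity of a $\rho$-dimensional space, extended by zero. The corresponding corner $R'$ of $s'$ is the sum of $R$ and at most $2q$ Jordan blocks. If $s\alpha=\beta s$, then $\alpha$ and $\beta$ are block triangular with a common $\rho\times\rho$ corner, and they have at most $2qM$ further entries. If $(\alpha,\beta)\in\ker\Phi$ and these further entries vanish, the corner commutes with $R'$. The centralizer of $R$ has dimension at most $\sum_\lambda kl$, and each additional Jordan block adds at most $2M$. Constant eigenvalues contribute at most $qM$. Thus
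\[
h\leq 7qM+\sum_\Sigma ekl\leq\tfrac{11}{20}n.
\]

The source of $\Phi$ has degree $0$. By the semistability of $A$ and $B$, its subsheaves have degree at most $2a\leq 2n$, and subsheaves of the target have degree at most $2\Delta+4b\leq 46n$. So $\deg\ker\Phi\geq-46n$, and subsheaves of $\coker\Phi$ have degree at most $48n$. Moreover $\rk\coker\Phi=h-(a-b)^2\leq h$. For a coherent sheaf on a curve, $h^0$ is at most the rank plus the maximal degree of a subsheaf. With Riemann--Roch this gives
\[
\dim\ker H^1(\Phi)\leq h^1(\ker\Phi)+h^0(\coker\Phi)\leq h(g+1)+96n.
\]

The Kodaira--Spencer map of $(A',B)$ takes values in $\ker H^1(\Phi)$, because $s$ and $s'$ deform over $T$. Let $A''\subseteq A'$ be the maximal destabilizing subsheaf. It has slope at least $\mu-62$. A trivial first-order deformation of $A'$ induces a trivial one of $A''$, since $\Hom(A'',A'/A'')=0$. By generic smoothness, the $A''$ therefore sweep out a locus of dimension at most
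\[
h(g+1)+96n\leq\tfrac{11}{20}n(g-1)+98n
\]
in their moduli space of semistable bundles. The associated polystable bundles fit into a family of this dimension, and each maps non-trivially to its $A''\subseteq\pi_*L$. This contradicts Lemma \ref{lemma-few}.

\emph{Case 2: $\sum_\Sigma ekl>n/2$.}
By \eqref{equation-spectral} we have $\sum_\Sigma l(e\delta+fM)\leq 2M\delta=48n$. So some $\Sigma$ satisfies
\begin{equation}
\label{equation-big}
e\delta+fM\leq 96ek.
\end{equation}
In particular $f\leq 96$ and $k\geq n/(4M)\geq q$.

Let $p:\Sigma'\to C$ be the normalization of $\Sigma$ and $\lambda:\Sigma'\to\mathbb{P}^1$ the other projection. By adjunction on $C\times\mathbb{P}^1$, the genus of $\Sigma'$ satisfies $g'\leq e(g-1+f)\leq e(g-1)+96e$. Hence $p$ has at most $192e\leq 96n$ branch points. Let
\[
V=\ker\big(s'-\lambda s:p^*A'\to p^*B\otimes\lambda^*\mathcal{O}(1)\big).
\]
It has rank $\kappa=a-\rho+k$, and $k\leq\kappa\leq k+q\leq 2k$. By the semistability of $p^*B$ and \eqref{equation-big},
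\[
\deg V\geq e\kappa\mu(A)-e\delta-fM\geq e\kappa(\mu-156).
\]

From \eqref{equation-spectral} we get $\kappa e\leq m+qM\leq\frac23n$ and $\kappa^2e\leq 4\delta M=96n$. Put
\[
\kappa'=\min\Big(\kappa,\Big\lfloor\frac{2n}{3\kappa e}\Big\rfloor\Big)\geq 1,\qquad\phi=\frac{\kappa'}{\kappa}.
\]
Then $\phi\geq 1/288$ and $\kappa'^2e\leq\frac23\phi n$. By the theorem of Mukai and Sakai, $V$ contains a stable bundle $V'$ of rank at most $\kappa'$ with
\[
\mu(V')/e\geq\mu-\varepsilon,\qquad\varepsilon:=(1-\phi)(g-1)+252.
\]

Let $G=p_*(V'\otimes\omega_p)$. Duality gives $\Hom(G,E)=\Hom(V',p^*E)$ for every vector bundle $E$ on $C$. So $G$ maps non-trivially to $\pi_*L$. Taking for $E$ a semistable quotient of $G$ shows that $\mu_{\min}(G)\geq\mu-\varepsilon$.

The pairs $(p,V')$ with the same numerical invariants lie in finitely many families of dimension at most
\[
96n+\kappa'^2(g'-1)+1\leq\tfrac23\phi n(g-1)+161n.
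\]
Adding $\rk G+n\varepsilon$, where $\rk G\leq n$, we obtain at most
\[
\Big(1-\frac{\phi}{3}\Big)n(g-1)+414n\leq n(g-1),
\]
because $g-1\geq 864\cdot 414$. There are only countably many numerical invariants, and $L$ is very general. This contradicts Lemma \ref{lemma-few}.
\end{proof}

\subsection{Higher rank}

The following lemma is proved for line bundles in \cite[Proposition 4.1]{b00}. For Galois covers, the criterion behind it is \cite[Lemma 3.3 (i)]{wei}: a stable bundle with pairwise non-isomorphic conjugates has stable direct image.

\begin{lemma}
\label{lemma-etale}
Let $p:C'\to C$ be a connected finite \'etale cover and $W$ a stable bundle on $C'$. Then $p_*(W\otimes\xi)$ is stable for general $\xi\in\Pic^0_{C'}$.
\end{lemma}

\begin{proof}
Let $\widetilde C\to C$ be the Galois closure. The pullback of $p_*(W\otimes\xi)$ is $\bigoplus_\sigma\sigma^*(W\otimes\xi)$, where $\sigma$ runs through the $C$-morphisms $\widetilde C\to C'$. The summands are semistable of the same slope, so $p_*(W\otimes\xi)$ is semistable.

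Let $\sigma\neq\tau$. Then $\sigma^*\neq\tau^*$ on $\Pic^0_{C'}$, since no non-trivial translation of the Jacobian preserves $C'$. If the summands for $\sigma$ and $\tau$ share a Jordan--H\"older factor, taking determinants confines $\sigma^*\xi\otimes\tau^*\xi^{-1}$ to a finite set. For general $\xi$ this does not happen.

A subbundle of $p_*(W\otimes\xi)$ of the same slope thus pulls back to the direct sum of its intersections with the summands. It is therefore a $p_*\mathcal{O}_{C'}$-submodule. So it comes from a subbundle of $W\otimes\xi$ of the same slope, and we conclude by the stability of $W$.
\end{proof}

\begin{theorem}
\label{theorem-rank}
Let $d\in\mathbb{Z}$ and $r\geq 1$ with $r(g-1)\geq 10^6$. Then the direct image under $\pi$ of a general vector bundle of rank $r$ and degree $d$ is stable.
\end{theorem}

\begin{proof}
Stability is open and the stack of such bundles is irreducible, so one example suffices. Factor $\pi$ as $D\to C_1\to C$, where $C_1\to C$ is \'etale and $D\to C_1$ is surjective on fundamental groups. Choose a connected \'etale cover $C'\to C_1$ of degree $r$. Then $D'=D\times_{C_1}C'$ is connected, and $C'$ has genus greater than $10^6$.

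By Theorem \ref{theorem-line} there is a line bundle $L'$ of degree $d$ on $D'$ with stable direct image on $C'$. By Lemma \ref{lemma-etale} we may twist $L'$ so that its direct image on $C$ is stable as well. As $D'\to D$ is \'etale of degree $r$, the direct image of $L'$ on $D$ has rank $r$ and degree $d$. It is the required example.
\end{proof}

\end{document}
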